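\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\di}{\operatorname{div}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\ep}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\wto}{\rightharpoonup}
\numberwithin{equation}{section}

\begin{document}

\title{Porous media: finite-time segregation and eventual regularity\\ for the Muskat problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
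We study two fluids of different densities and arbitrary viscosities in a porous medium, in any dimension. The initial state is any finite-energy perturbation of equilibrium confined to a horizontal layer. Nothing is assumed about its regularity, its topology or the Rayleigh-Taylor condition. We prove that every entropy solution of Otto's relaxation of the Muskat problem becomes classical in finite time: the fluids separate completely, and the interface is from then on a stable analytic graph. The same holds in a larger class of admissible solutions, in which we prove global existence for all such data.
\end{abstract}

\section{Introduction}

Let two incompressible fluids fill a homogeneous porous medium $\Omega=\X\times\R$, where $\X$ is either $\R^d$ (the asymptotically flat case) or $(\R/L\mathbb{Z})^d$ (the periodic case). The physical dimension is $d=2$, while $d=1$ describes a Hele-Shaw cell. We write $X=(x,z)$ and $n=d+1$, and $e$ is the upward unit vector. The light fluid has viscosity $\mu_1>0$, the heavy one has viscosity $\mu_2>0$, and $\nu=\mu_2-\mu_1$ is arbitrary. Let $s$ be the indicator function of the heavy fluid. After choosing units and subtracting the hydrostatic pressure of the light fluid, conservation of mass and Darcy's law give the Muskat problem
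\begin{equation}\label{muskat}
\partial_ts+\di(su)=0,\qquad \di u=0,\qquad \mu(s)u=-\nabla p-se,\qquad \mu(s)=\mu_1+\nu s.
\end{equation}
If $N$ is a normal to the interface pointing into the light fluid, the Rayleigh-Taylor condition (R-T) reads $(e+\nu u)\cdot N>0$.

A. C\'ordoba, D. C\'ordoba and Gancedo proved local existence under R-T in two dimensions \cite{CCG2} and, for connected and simply connected interfaces, in three \cite{CCG3}. See \cite{NP} for graphs in all subcritical Sobolev spaces. Solutions are global for data of small or medium size in critical norms \cite{CCGS,Cam1,GGPS}. Large stable solutions, however, can turn over \cite{CCFGL} and then lose smoothness \cite{CCFG}.

When R-T fails, the interface is replaced by a mixing zone in which $s\in[0,1]$ is a volume fraction. Otto \cite{Otto} derived a nonlocal conservation law for this regime. Sz\'ekelyhidi \cite{Sz} and Mengual \cite{Men} computed the relaxation of \eqref{muskat}. Mixing solutions have been constructed for a short time from curved unstable interfaces and from turned ones \cite{CCF,CFM,LM}, and entropy solutions of Otto's system have been constructed for a short time from analytic unstable graphs \cite{CFG}.

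These results leave open the fate of a large solution. Does the mixing zone ever disappear, and does the interface return? For one fluid there is a comparison principle, and Alazard and Koch \cite{AK} deduced eventual analyticity from the obstacle problem. For two fluids neither tool is available for large data. The closest result we know is due to Cameron \cite{Cam2} and is conditional: for $\nu=0$, a classical periodic graph of height one is global provided that its slope stays below $M\ge2$ during a time of order $M^5\log M$.

The purpose of this paper is to answer the question without any such condition. For $g:\X\to\R$ put
$$
\chi_g=\one_{\{z<g(x)\}},\qquad E[s|g]=\int_\Omega|s-\chi_g|\,|z-g(x)|\,dX,
$$
so that $E[s|0]$ is the potential energy. Admissible solutions $(s,u,m)$ are defined in section 2; here $m$ is the flux of heavy fluid relative to the mean flow, and the definition involves a constant $K$. The class contains the finite-energy classical solutions satisfying R-T and all the finite-energy entropy solutions of Otto's system, with $K$ depending only on the viscosities.

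\begin{thm}\label{main}
There is $C=C(d,\mu_1,\mu_2,K)$ with the following property. Let $s_0:\Omega\to[0,1]$ be measurable, with $s_0=\chi_0$ for $|z|>H>0$ and $E_0=E[s_0|0]<\infty$. Put
$$
T_*=C\big(H+E_0^{1/(d+2)}\big).
$$
Let $(s,u,m)$ be any admissible solution on $[0,T)$ with datum $s_0$ and constant $K$, where $T_*<T\le\infty$. Then there is a real analytic function $f$ on $\X\times[T_*,\infty)$ such that
$$
s(t)=\chi_{f(t)}\quad\text{and}\quad m=0\qquad\text{for }T_*\le t<T.
$$
The graph of $f$ is a classical solution of \eqref{muskat} for all $t\ge T_*$, whose velocity is $u$ for $t<T$. It satisfies $|\nabla f|\le1$, the R-T condition in the form $1+\nu\partial_tf\ge1/2$, and
\begin{equation}\label{decay}
\|\partial^\alpha_{x,t}f(t)\|_{L^2(\X)}\le C^{1+|\alpha|}\,\alpha!\;E_0^{1/2}\,t^{-|\alpha|}\qquad\text{for every }\alpha.
\end{equation}
\end{thm}

\begin{thm}\label{exist}
There is $K_0=K_0(d,\mu_1,\mu_2)$ such that every measurable $s_0:\Omega\to[0,1]$ with $E[s_0|0]<\infty$ is the datum of an admissible solution on $[0,\infty)$ with constant $K_0$. It is obtained from Otto's system by vanishing diffusion.
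\end{thm}

The two theorems give a picture like Leray's for the Navier-Stokes equations \cite{Leray}. Arbitrary data, with overhangs, drops, handles or mixed regions, have global solutions, and each of these is classical after a time fixed by the scaling of the problem. There is also a consequence which involves only classical solutions.

\begin{cor}\label{classical}
Consider a classical finite-energy solution of \eqref{muskat}, with an interface of any topology and a datum as in Theorem \ref{main}. If it exists and satisfies R-T beyond the time $T_*$, with $K=1$, then it does so for all time.
\end{cor}

No bound for the slope or the curvature enters this time. We do not prove uniqueness before $T_*$. Nor do we claim that the solutions of Theorem \ref{exist} have a sharp interface, or satisfy Otto's flux law exactly, before that time.

Section 2 presents the relaxed equations, and section 3 constructs the small classical solutions used for comparison. Section 4 outlines the proof. In section 5 we extract geometric information from a weak form of R-T. It is used in section 6 to control the relative energy and in section 7 to show that the mixing zone shrinks. Section 8 completes the proof of Theorem \ref{main}, and the appendix contains that of Theorem \ref{exist}.

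\section{The relaxed equations}

Let $s\in[0,1]$ be the fraction of heavy fluid, $u$ the mean velocity, and $J=su+m$ the flux of heavy fluid. We use the notation
$$
w=e+\nu u,\qquad \beta=-m\cdot w,\qquad \omega(s)=s(1-s),\qquad G=G(s)=\frac{\omega(s)}{\mu_2(1-s)+\mu_1s}.
$$
In Otto's model each fluid obeys Darcy's law with a common pressure:
\begin{equation}\label{darcy}
J=-\frac{s}{\mu_2}(\nabla p+e),\qquad u-J=-\frac{1-s}{\mu_1}\nabla p.
\end{equation}
Together with conservation of mass, this is equivalent to
\begin{equation}\label{otto}
\partial_ts+\di J=0,\qquad\di u=0,\qquad\mu_1u+sw+\nu m=-\nabla p,\qquad m=-Gw.
\end{equation}
An \emph{entropy solution} is a weak solution of \eqref{otto} such that
$$
\partial_t\eta(s)+\di\big(\eta(s)u-G_\eta(s)w\big)\le0,\qquad G_\eta(s)=\int_0^s\eta'G',
$$
for every smooth convex $\eta$. We only need $\eta=-\omega$. In that case $G_\eta(s)=-c_0s+G_0(s)$, where $c_0=2\int_0^1G$ and $G_0(0)=G_0(1)=0$. The inequality becomes
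\begin{equation}\label{entropy}
c_0\di(sw)\le\partial_t\omega(s)+\di\big(\omega(s)u+G_0(s)w\big).
\end{equation}

The next definition retains the features of \eqref{otto} and \eqref{entropy} which survive the vanishing diffusion limit. In that limit the velocity may oscillate in time. To record this we allow $u$, $m$ and $p$, but not $s$, to depend on a parameter $\varpi\in(0,1)$, and $\av{\cdot}$ denotes the mean over $\varpi$. The parameter is needed only for Theorem \ref{exist}, and the brackets may be ignored on a first reading.

\begin{defn}\label{def}
An \emph{admissible solution} on $[0,T)$ with constant $K\ge1$ is a triple $(s,u,m)$, with $0\le s\le1$ and $s$ weak-$*$ continuous in time, which has finite energy,
$$
\sup_{t\le T'}E[s(t)|0]+\int_0^{T'}\!\!\int_\Omega\big(G+\av{|u|^2}\big)<\infty\qquad\text{for all }T'<T,
$$
and satisfies, almost everywhere or in the sense of distributions,
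\begin{gather}
\partial_ts+\di\av{su+m}=0,\qquad\di u=0,\qquad\mu_1u+sw+\nu m=-\nabla p,\tag{A1}\label{A1}\\
|m|^2\le G\beta,\tag{A2}\label{A2}\\
G\le K\av{\beta+G|u|^2},\tag{A3}\label{A3}\\
\di\av{sw}\le\partial_ta+\di b\quad\text{for some $a,b$ with}\quad0\le a\le KG,\quad|b|\le KG\av{1+|u|}.\tag{A4}\label{A4}
\end{gather}
\end{defn}

Conditions \eqref{A1} and \eqref{A2} define the subsolutions of \cite{Sz,Men}. Condition \eqref{A3} says that a mixture at rest segregates at a definite rate. Entropy solutions are admissible, by \eqref{entropy} and because $\beta=G|w|^2$ and $1\le2|w|^2+2\nu^2|u|^2$.

If $s\in\{0,1\}$, then $m=0$, \eqref{A1} is \eqref{muskat}, and \eqref{A4} reads $w\cdot\nabla s\le0$, which is R-T in its non-strict form. Thus stable classical solutions are admissible with $K=1$, and Corollary \ref{classical} is a particular case of Theorem \ref{main}.

\begin{rem}
Neither \eqref{A3} nor \eqref{A4} can be removed from Theorem \ref{main}. In the periodic case take $u=m=0$ and $s=s(z)$. A smooth nonincreasing profile is a steady state satisfying everything but \eqref{A3}. A stack of alternating pure layers satisfies everything but \eqref{A4}.
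\end{rem}

From now on $c$, $C$ and the constants in $O(\cdot)$ depend only on $d,\mu_1,\mu_2,K$. By \eqref{A2},
\begin{equation}\label{mbound}
|m|\le G|w|,\qquad0\le\beta\le G|w|^2.
\end{equation}
Moreover
$$
\frac{\nu^2G}{\mu(s)}=\frac{\nu^2\omega}{\mu_1\mu_2+\nu^2\omega}\le\frac{\nu^2}{(\mu_1+\mu_2)^2}<1,
$$
so \eqref{A2} also gives
\begin{equation}\label{coercive}
\mu(s)|\xi|^2+2\nu m\cdot\xi+\beta\ge c\,(|\xi|^2+\beta)\qquad\text{for every }\xi\in\R^n.
\end{equation}

The class has two symmetries, both preserving $K$. One is the dilation $(X,t)\mapsto(RX,Rt)$. The other exchanges the fluids: if $\mathcal R$ is the reflection $z\mapsto-z$, then $(1-s,\mathcal Ru,-\mathcal Rm)\circ\mathcal R$ is admissible for the viscosities $\mu_2,\mu_1$.

\section{Classical solutions: choosing the comparison flows}

Global existence for small data is well known (see \cite{GGPS}). We give a short proof of the version we need. Fix $l=d+3$ and let $\Lambda=(-\Delta_x)^{1/2}$. In sections 3, 6 and 7 we assume $L\ge1$ in the periodic case, and no constant depends on $L$.

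\begin{prop}\label{small}
There is $\ep_0>0$ such that each $g_0$ with $\|g_0\|_{H^l(\X)}\le\ep_0$ generates a global classical solution $\chi_{g(t)}$ of \eqref{muskat}, $g(t)=S(t)g_0$, with velocity $U\in L^2(\Omega\times(0,\infty))$ and the following properties.
\begin{itemize}
\item[i)] $S(t)0=0$ and $\|S(t)g_0-S(t)g_0'\|_{H^l}\le C\|g_0-g_0'\|_{H^l}$. Also $S(t)g(t')=g(t+t')$ whenever $\|g(t')\|_{H^l}\le\ep_0$.
\item[ii)] The $C^1$ norms in space and time of $\nabla g$, of $g_t$, and of $U$ on each side of the interface are at most $C\|g_0\|_{H^l}$. The traces of $U$ are bounded in $L^2(\X)$.
\item[iii)] $\|\partial^\alpha_{x,t}g(t)\|_{H^l}\le C^{1+|\alpha|}\alpha!\,t^{-|\alpha|}\|g_0\|_{H^l}$ for $t>0$ and every $\alpha$.
\end{itemize}
\end{prop}

\begin{proof}
Let $\tilde g=e^{-|y|\Lambda}g$, $\Psi(x,y)=(x,y+\tilde g)$ and $V=(\det D\Psi)(D\Psi)^{-1}U\circ\Psi$. With $\mu_+=\mu_1$ and $\mu_-=\mu_2$, problem \eqref{muskat} becomes
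\begin{equation}\label{flat}
\di V=0,\qquad\mu_\pm V+\nabla\phi^\pm=F\ \text{ in }\{\pm y>0\},\qquad\phi^--\phi^+=g,\quad g_t=V\cdot e\ \text{ on }\{y=0\},
\end{equation}
where $F=\mu_\pm\big(I-(\det D\Psi)^{-1}D\Psi^TD\Psi\big)V$. Let $\mathcal H$ be the space of functions which are $H^l$ in $(x,y,t)$, $t>0$, on each side of $y=0$. It is an algebra embedded in $C^1$ on each side. Put
$$
\|(g,V)\|=\|g\|_{C_b([0,\infty);H^l)}+\|\Lambda^{1/2}g\|_{H^l(\X\times(0,\infty))}+\|V\|_{\mathcal H}.
$$
By Plancherel's theorem this norm controls $\|\nabla\tilde g\|_{\mathcal H}$.

Consider \eqref{flat} first with $F\in\mathcal H$ given. At each time the first three equations form an elliptic transmission problem, whose solution satisfies $\|V\|_2\le C(\|F\|_2+\|\Lambda^{1/2}g\|_2)$. Testing the second equation with $\operatorname{sgn}(y)\nabla e^{-|y|\Lambda}\psi$, for $\psi=\psi(x)$, we see that the last one is equivalent to
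$$
(\mu_1+\mu_2)g_t+\Lambda g=\Lambda^{1/2}\ell(F).
$$
Here $\ell:L^2(\Omega)\to L^2(\X)$ is bounded and commutes with horizontal translations. The $H^l$ energy estimate bounds $g$ in $C_bH^l$ and $\Lambda^{1/2}g$ in $L^2H^l$. The equation then bounds the time derivatives of $\Lambda^{1/2}g$ one after another. The elliptic estimate bounds the $(x,t)$ derivatives of $V$, and the $y$ derivatives are recovered from the divergence and the curl of $V$. Hence
$$
\|(g,V)\|\le C\big(\|g_0\|_{H^l}+\|F\|_{\mathcal H}\big).
$$
The actual $F$ is an analytic function of $(\nabla\tilde g,V)\in\mathcal H$ vanishing to second order at the origin. The contraction principle gives a solution which is unique in a small ball, together with i) and ii).

For iii) we use Angenent's parameter trick \cite{Ang}. Replace the last equation of \eqref{flat} by $g_t=\lambda V\cdot e+\zeta\cdot\nabla g$, with $(\lambda,\zeta)$ in a small fixed complex neighborhood of $(1,0)$. The same argument gives a solution which is holomorphic in $(\lambda,\zeta)$ and has norm at most $C\|g_0\|_{H^l}$. For real parameters it equals $g(x+t\zeta,\lambda t)$, by uniqueness. Cauchy's estimates finish the proof.
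\end{proof}

A \emph{comparison flow of size $\ep$} is a time translate of one of these solutions for which the $C^1$ norms in ii) are at most $\ep$. We denote its pressure by $P$ and the traces of $U$ from above and below by $U^+$ and $U^-$. We also put
$$
N=(-\nabla g,1),\qquad\tau=U^--U^+,\qquad\sigma=\frac{1+\nu g_t}{|N|^2}.
$$
These are functions of $(x,t)$, and $\tau$ and $\sigma-1$ are $O(\ep)$ in $C^1$. Continuity of the normal velocity and of the pressure gives
\begin{equation}\label{jump}
U^\pm\cdot N=g_t,\qquad\tau\cdot N=0,\qquad\mu_2U^--\mu_1U^++e=\sigma N.
\end{equation}
To compare an admissible solution with such a flow we use
\begin{gather*}
y=z-g(x,t),\qquad\delta=s-\chi_g,\qquad v=u-U,\qquad\xi=v-\delta\tau,\qquad\pi=p-P,\\
\cE(t)=\int_\Omega|\delta y|,\qquad\cD=\av{|\xi|^2+\beta},\qquad D(t)=\int_\Omega\cD.
\end{gather*}

\section{Outline of the proof}

After a dilation, $H$ and $E_0$ are as small as we wish. This says nothing about the small scales, where the solution may still be arbitrarily complicated. The proof carries the smallness down to them in the following steps.

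1) Call a point good if the velocity and the dissipation are small on average at all scales around it. Condition \eqref{A4} prevents a good point of heavy fluid from lying above a good point of light fluid (section 5). The two kinds of points are therefore separated by a Lipschitz graph, and the maximal inequality bounds the volume of the remaining ones by the dissipation. The model for this step is the Lipschitz approximation of minimal surfaces \cite{Maggi}.

2) The relative energy $\cE$ decreases at a rate comparable to $D$, except for a term produced by the shear $\tau$. The graph found in 1) is bounded in $H^{1/2}$ by the dissipation and the energy, and this allows us to absorb that term (section 6). For relative energies in other interface problems see \cite{FH}.

3) Small energy does not exclude small drops far from the interface. An iteration in the manner of De Giorgi \cite{DG}, with levels which descend in time, shows that they are removed at a definite speed (section 7).

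4) Given a comparison flow, we wait for a time of order $r$ and then add to it a mollification of the graph found in 1). The width of the mixing zone is halved, and the relative energy is divided by a prescribed large factor. We repeat this with $r=1,\frac12,\frac14,\dots$ The waiting times are summable, and so are the corrections in $H^l$. At the limit time the relative energy is zero, and by 2) it remains zero (section 8).

\section{Finding an interface: the Rayleigh-Taylor condition revisited}

We begin with a quantitative variant of Murat's lemma \cite{Murat}.

\begin{lemma}\label{compact}
Let $O$ be an open subset of a Euclidean space of dimension at least two, and let $0\le s_k\le1$ converge weak-$*$ to $s$ in $O$. Suppose that for each coordinate $i$
$$
\partial_is_k\le\di(F^i_k+R^i_k)+\lambda^i_k,
$$
where $F^i_k$ is bounded in $L^2_{loc}$, $R^i_k\to0$ in $L^{3/2}_{loc}$, and $\lambda^i_k$ is bounded in $L^1_{loc}$. Then for $\phi\in C^\infty_c(O)$
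$$
\limsup_k\int\phi^2(s_k-s)^2\le C\limsup_k\sum_i\int\phi^2|F^i_k|^2,
$$
with $C$ depending only on the dimension.
\end{lemma}

\begin{proof}
Take a subsequence which realizes the left side and along which $F^i_k\wto F^i$. The difference of the two sides in the hypothesis is a bounded sequence of nonnegative distributions, hence a locally bounded sequence of measures. So $f_k=\phi(s_k-s)$ satisfies
$$
\partial_if_k=\di\big(\phi(F^i_k-F^i+R^i_k)\big)+\mathfrak m^i_k,
$$
with bounded measures $\mathfrak m^i_k$ supported in $\operatorname{supp}\phi$. Insert this in $f_k=\sum_i\partial_i\Delta^{-1}\partial_if_k$, multiply by $f_k$ and integrate. The functions $\partial_i\Delta^{-1}\mathfrak m^i_k$ are precompact in $L^1_{loc}$ and $f_k\to0$ weak-$*$ in $L^\infty$, so their contribution tends to zero. The Riesz transforms are bounded in $L^2$ and $L^{3/2}$. Therefore $\|f_k\|_2^2\le C\|f_k\|_2\sum_i\|\phi(F^i_k-F^i)\|_2+o(1)$, which implies the claim.
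\end{proof}

The lemma applies in space-time to our solutions. Indeed, the continuity equation, the curl of Darcy's law and \eqref{A4} give
\begin{equation}\label{three}
\begin{gathered}
\partial_ts=-\di\av J,\qquad
\partial_{x_i}s=\partial_z\av{\mu_1u_i+\nu J_i}-\partial_{x_i}\av{\mu_1u_n+\nu J_n},\\
\partial_zs\le\partial_ta+\di\big(b+\nu\av{m-J}\big).
\end{gathered}
\end{equation}

Suppose that for each $t$ we have chosen nested intervals $I_\rho(t)$ of length $\rho$ whose closures contain $t$. Put
$$
Q_\rho=Q_\rho(X,t)=\{|x'-x|<\rho,\ |z'-z|<\rho\}\times I_\rho(t),
$$
and let $Q^+_\rho$ and $Q^-_\rho$ be its halves $z'>z$ and $z'<z$. Periodic solutions are lifted to $\R^n$. Given $0<\eta_0\le1/(2K)$, we say that $(X,t)$ is \emph{$r$-good} if it is a Lebesgue point of $s$, $\av{|u|^2}$ and $\av\beta$, conditions \eqref{A1}--\eqref{A4} hold in the interior of $Q_r$, and
$$
\fint_{Q_\rho}\av{|u|^2+\beta}\le\eta_0\qquad\text{for all }0<\rho\le r.
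$$
A good point is \emph{heavy} if $s>1/2$ there, and \emph{light} otherwise. Since $K\av{|u|^2}\le1/2$ at a good point, \eqref{A3} gives there
\begin{equation}\label{pure}
\min(s,1-s)\le C\av\beta.
\end{equation}

\begin{lemma}\label{good}
Let $\gamma_0=2^{-d-4}$. One can fix $\eta_0=\eta_0(d,\mu_1,\mu_2,K)$ so that the following holds.
\begin{itemize}
\item[i)] For all $\rho\le r$ we have $\fint_{Q^-_\rho}(1-s)\le\gamma_0$ at a heavy $r$-good point, and $\fint_{Q^+_\rho}s\le\gamma_0$ at a light one.
\item[ii)] If $(x,z,t)$ is heavy, $(x',z',t)$ is light, both are $r$-good and $0<z-z'\le r$, then $|x-x'|>z-z'$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\gamma=2^{-n-3}\gamma_0$. We claim that, for small $\eta_0$, the bound $\fint_{Q_\rho}\av{|u|^2+\beta}\le\eta_0$ implies
\begin{equation}\label{onescale}
\fint_{Q_\rho}\big|s-\one_{\{z'<z-\kappa\rho\}}\big|\le\gamma\qquad\text{for some }\kappa\in[-1,1].
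\end{equation}
Otherwise, after rescaling, there are solutions in a fixed unit cylinder which violate \eqref{onescale} and satisfy $\int\av{|u_k|^2+\beta_k}\to0$. By \eqref{A3}, $G(s_k)\to0$ in $L^1$. Hence $u_k$, $m_k$, $J_k$, $a_k$ and $b_k$ tend to zero in $L^2$. By \eqref{three} and Lemma \ref{compact}, a subsequence of $s_k$ converges in $L^1$. The limit takes only the values $0$ and $1$, and by \eqref{three} it is a nonincreasing function of $z'$ alone. This is a contradiction.

Consider a heavy point. Letting $\rho\to0$ in \eqref{onescale} gives $1-s\le\gamma$ there, so i) holds for all small $\rho$. Suppose it holds for $\rho/2$, where $\rho\le r$. Since $|Q_\rho|=2^{n+2}|Q^-_{\rho/2}|$, we obtain from \eqref{onescale}
$$
\min(2\kappa_+,1)\le\gamma_0+2^{n+2}\gamma=\tfrac32\gamma_0.
$$
Hence $\fint_{Q^-_\rho}(1-s)\le\kappa_++2\gamma\le\gamma_0$, and i) follows by induction. Light points are treated in the same way.

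If ii) failed, put $\rho=z-z'$. The sets $Q^-_\rho(x,z,t)$ and $Q^+_\rho(x',z',t)$ would share at least a fraction $2^{-d}>2\gamma_0$ of their volume, which contradicts i).
\end{proof}

\section{Controlling the relative energy}

\begin{prop}\label{stab}
There is $\ep_1>0$ such that, for an admissible solution and a comparison flow of size $\ep\le\ep_1$ on $I=[t_1,t_1+r]$, with $0<r\le1$,
\begin{equation}\label{stab1}
\sup_I\cE+\int_ID\,dt\le C\,\cE(t_1).
\end{equation}
Moreover there are $t\in[t_1+r/2,t_1+r]$ and $h:\X\to\R$ such that
\begin{equation}\label{stab2}
\|s(t)-\chi_{g(t)+h}\|_{L^1}+\|h\|^2_{L^2}+\|h\|^2_{\dot H^{1/2}}\le\frac Cr\,\cE(t_1).
\end{equation}
\end{prop}

\begin{proof}
Since $|\delta|\le1$, on each vertical line we have
\begin{equation}\label{bath}
\Big(\int|\delta|\,dy\Big)^2\le4\int|\delta y|\,dy.
\end{equation}
The same inequality for $s-\chi_0$ gives $\cE\le C(E[s|0]+\|g\|_2^2)$. Also $\|\delta\tau\|_2^2\le2\|\tau\|_{L^4}^2\cE^{1/2}$. Thus the left side of \eqref{stab1} is finite. As $|u|\le|\xi|+C\ep$, conditions \eqref{A2} and \eqref{A3} give, for small $\ep$,
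\begin{equation}\label{GD}
G+\av{|m|+|m|^2}\le C\cD.
\end{equation}

\medskip\noindent\emph{Step 1: a Lipschitz interface.}
Take $I_\rho(t)=t+\frac\rho r(I-t)$. Let $\mathcal B\subset\Omega\times I$ consist of the points which are not $r$-good and those at which $\fint_{Q_r}|\delta y|>r/1000$. We have $\av{|u|^2+\beta}\le2\cD+C\ep^2$. The weak type maximal inequality and Chebyshev's inequality therefore give
$$
|\mathcal B|\le C\int_ID+\frac Cr\int_I\cE.
$$
Let $\mathcal B_t$ be the slice of $\mathcal B$ at time $t$, and put $\cQ(t)=D(t)+\cE(t)+|\mathcal B_t|$. Then
\begin{equation}\label{Q}
\int_I\cQ\le C\Big(\int_ID+\sup_I\cE\Big).
\end{equation}

A heavy point outside $\mathcal B$ has $y\le r/4$. Otherwise $y\ge r/16$ in the top eighth of $Q^-_r$. By Lemma \ref{good} i) the integral of $s$ over that set is at least $|Q_r|/32$, so $\fint_{Q_r}|\delta y|\ge r/512$, a contradiction. Likewise a light point outside $\mathcal B$ has $y\ge-r/4$.

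Fix $t$ and define, in the coordinates $(x,y)$,
$$
h(x)=\max\Big\{-\frac r4,\ \sup\big(y'-2|x-x'|\big)\Big\},
$$
where the supremum is over the heavy points $(x',y')\notin\mathcal B_t$. Then $|\nabla h|\le2$, $|h|\le r/4$, and these heavy points lie in $\{y\le h\}$. Suppose that a light point $(x,y)\notin\mathcal B_t$ had $y<h(x)$. There would be a heavy one with $2|x-x'|<y'-y\le r/2$, hence with $|x-x'|<z'-z\le r$. This contradicts Lemma \ref{good} ii). So the light points outside $\mathcal B_t$ lie in $\{y\ge h\}$.

Put $\delta_h=\chi_{g+h}-\chi_g$. By \eqref{pure}, for almost every $t$,
\begin{equation}\label{approx}
\|\delta-\delta_h\|_2^2\le\|\delta-\delta_h\|_1\le C\cQ,\qquad\|h\|_2^2=2\int|\delta_hy|\le C\cQ.
\end{equation}

\medskip\noindent\emph{Step 2: the pressure.}
Let $\hat y=\min(|y|,1)$ and $W=e+\nu U$. Subtracting the two Darcy laws we get
$$
-\nabla\pi=\mu(s)\xi+\nu m+\delta\big(\mu(s)\tau+W\big).
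$$
By \eqref{jump}, $\mu_2\tau+W^+=\mu_1\tau+W^-=\sigma N$. Since $\delta=s$ for $y>0$ and $\delta=s-1$ for $y<0$, on both sides the last term equals $\delta\sigma N-\nu\omega(s)\tau+O(\ep|\delta|\hat y)$. Thus
\begin{equation}\label{gradpi}
\nabla\pi+\delta\sigma N=-\mu(s)\xi-\nu m+O\big(\ep G+\ep|\delta|\hat y\big).
\end{equation}
Let $\nabla'=\nabla_x+\nabla g\,\partial_z$ be the horizontal gradient at constant $y$. The term $\delta\sigma N$ does not contribute to $\nabla'\pi$, so
\begin{equation}\label{piL2}
\av{\|\nabla'\pi\|_2^2+\|\partial_y\pi+\sigma\delta\|_2^2+\|\partial_y\pi+\sigma\delta_h\|_2^2}\le C\cQ.
\end{equation}

Consider $\pi^+=\pi-\sigma\min(y,0)$ in $\{y>h\}$ and $\pi^-=\pi+\sigma\max(y,0)$ in $\{y<h\}$. In these domains $\partial_y\pi^\pm=\partial_y\pi+\sigma\delta_h$. Hence $\av{\|\nabla\pi^\pm\|_2^2}\le C\cQ$, by \eqref{approx} and \eqref{piL2}. The trace theorem for Lipschitz graphs gives the same bound for the squared $\dot H^{1/2}$ norms of their traces on $\{y=h\}$. Now $\pi\in H^1_{loc}$ has a single trace $\bar\pi$ there, and on that graph
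$$
\pi^--\pi^+=\sigma h,\qquad\bar\pi=\pi^++\min(\sigma h,0).
$$
Bounded Lipschitz functions are multipliers of $H^{1/2}$, so we conclude that
\begin{equation}\label{half}
\|h\|^2_{H^{1/2}}+\av{\|\bar\pi\|^2_{\dot H^{1/2}}}\le C\cQ.
\end{equation}

\medskip\noindent\emph{Step 3: the shear term.}
We claim that
\begin{equation}\label{shear}
\Big|\int_\Omega\delta\,\tau\cdot\av{\nabla\pi}\Big|\le C\ep\cQ.
\end{equation}
Since $\tau\cdot N=0$, we have $\tau\cdot\nabla\pi=\tau'\cdot\nabla'\pi$, where $\tau'$ is the horizontal part of $\tau$. The integral converges absolutely, so after a cutoff we may assume that $\tau'$ has compact support and $\|\tau'\|_{C^1}\le C\ep$. By \eqref{approx} and \eqref{piL2}, replacing $\delta$ by $\delta_h$ costs at most $C\ep\cQ$. Integration by parts gives
$$
\int_\Omega\delta_h\,\tau'\cdot\nabla'\pi=\int_\X\int_0^{h}\tau'\cdot\nabla'\pi\,dy\,dx
=-\int_\X\bar\pi\,\di(h\tau')\,dx+\int_\Omega\delta_h\,y\,(\di\tau')\,\partial_y\pi.
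$$
The first term on the right is at most $C\ep\|\bar\pi\|_{\dot H^{1/2}}\|h\|_{H^{1/2}}$ in absolute value. The second is at most $C\ep(\|h\|_2^2+\|\partial_y\pi+\sigma\delta_h\|_2^2)$. This proves \eqref{shear}.

\medskip\noindent\emph{Step 4: the energy identity.}
We use the weight $\vartheta=y+(\sigma-1)\hat y\operatorname{sgn}y$. By \eqref{jump},
\begin{equation}\label{weight}
\tfrac12|\delta y|\le\delta\vartheta\le2|\delta y|,\qquad\nabla\vartheta=\sigma N+O(\ep\hat y),\qquad\partial_t\vartheta+U\cdot\nabla\vartheta=O(\ep\hat y).
\end{equation}
The equation for $\delta$ is $\partial_t\delta+\di\av{\delta u+m+\chi_gv}=0$. We test it with $\vartheta\psi_R$, where $\psi_R$ is a standard cutoff at a large scale $R$, depending only on $z$ in the periodic case. The term $\chi_gv$ does not contribute, because $\chi_g\nabla(\vartheta\psi_R)=\nabla(\psi_R\min(\vartheta,0))$ and $\di v=0$. We add the identity $\int v\cdot\nabla((\pi-\pi_R)\psi_R)=0$, with $\pi_R$ constant in space, and obtain
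\begin{align*}
\frac d{dt}\int\delta\vartheta\psi_R={}&\int\psi_R\big\langle\delta(\partial_t\vartheta+U\cdot\nabla\vartheta)+m\cdot\nabla\vartheta+v\cdot(\delta\nabla\vartheta+\nabla\pi)\big\rangle\\
&+\int\nabla\psi_R\cdot\big\langle\vartheta m+\vartheta\delta u+(\pi-\pi_R)v\big\rangle.
\end{align*}

The last integral tends to zero in $L^1(I)$ as $R\to\infty$. For its first term, $m$ is integrable and $|\vartheta\nabla\psi_R|\le C$. The second is at most $C\av{\|u\|_2}(\cE/R)^{1/2}$. For the third, take a box of size $CR$ in $(x,y)$ which contains the support of $\psi_R$, and let $\pi_R$ be the mean of $\pi$ on it. Compare $\pi$ with its vertical mean by \eqref{piL2} and \eqref{bath}, and that mean with $\pi_R$ by Poincar\'e's inequality in $x$. This gives $\av{\|\pi-\pi_R\|^2_{L^2(\mathrm{box})}}\le CR^2\cQ$. It remains to note that the $L^2$ norm of $v$ on $\operatorname{supp}\nabla\psi_R\times I$ tends to zero.

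In the first integral we use $\nabla\vartheta=e+O(\ep)=w-\nu\xi+O(\ep)$, which gives
$$
m\cdot\nabla\vartheta=-\beta-\nu m\cdot\xi+O(\ep|m|).
$$
We then write $v=\xi+\delta\tau$ and apply \eqref{GD}, \eqref{gradpi}, \eqref{weight} and $\tau\cdot N=0$. The result is
$$
\frac d{dt}\int\delta\vartheta+\int\av{\mu(s)|\xi|^2+2\nu m\cdot\xi+\beta}=\int\delta\,\tau\cdot\av{\nabla\pi}+O\big(\ep(D+\cE)\big).
$$
By weak continuity this can be integrated between any two times of $I$. From \eqref{coercive}, \eqref{shear} and \eqref{Q} we get
$$
\sup_I\cE+\int_ID\le C\cE(t_1)+C\ep\Big(\sup_I\cE+\int_ID\Big),
$$
and \eqref{stab1} follows for small $\ep$. By \eqref{Q}, $\cQ(t)\le C\cE(t_1)/r$ on a set of positive measure in the second half of $I$. Then \eqref{approx} and \eqref{half} give \eqref{stab2}.
\end{proof}

\section{Estimates for the evolution of the mixing zone}

\begin{prop}\label{clear}
There are $c_*\in(0,1)$, $\ep_2\in(0,\ep_1]$ and, for each $\theta\in(0,1)$, a number $\eta(\theta)>0$ with the following property. Consider an admissible solution and a comparison flow of size $\ep\le\ep_2$ on $[t_1,t_1+r]$, with $0<r\le1$. If
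$$
\cE(t_1)\le\eta(\theta)\,r^{n+1}\qquad\text{and}\qquad\delta(t_1)=0\ \text{ for }|y|>c_*r/2,
$$
then $\delta(t)=0$ for $|y|>3\theta r$ and all $t\in[t_1+r/2,t_1+r]$.
\end{prop}

\begin{proof}
We apply Proposition \ref{stab} and rescale so that $t_1=0$ and $r=1$. Then $\sup\cE+\int_0^1D\le C\eta$, and $|U|,|\nabla g|,|g_t|\le\ep$. By the exchange of the fluids it is enough to consider $y>0$, where $\delta=s$. The constants $C$ below are independent of $c_*$, $\theta$ and the index $j$. The constants $C_\theta$ may also depend on $\theta$.

\medskip\noindent\emph{Step 1: the levels.}
The velocity is small only on average in time, so the levels must be allowed to rise when it is large. With constants $A_\theta$ and $C_1=C_1(c_*)\ge1$, to be fixed in Steps 2 and 3, put
$$
A(t)=A_\theta\int_{\{y>\theta\}}\av{s+|v|^2}\,dX,\qquad
\mathcal T=\Big\{t\in[0,1]:\ \sup_{\rho>0}\frac1\rho\int_{t-\rho}^tA>\frac{\eta_0}8\Big\},
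$$
where $A=0$ for $t<0$, and let $\Theta=C_1A+\one_{\mathcal T}$. Since $\int_{\{y>\theta\}}s\le\cE/\theta$ and $v=\xi+\delta\tau$, we have $\int_0^1A\le C_\theta\eta$. By the maximal inequality, $\int_0^1\Theta\le\theta$ if $\eta$ is small. Define
$$
\lambda(t)=\theta+c_*\big(\tfrac12-t\big)_++\int_0^t\Theta,\qquad\Omega_j(t)=\{y>\lambda(t)+\theta(1-2^{-j})\},\quad j\ge0,
$$
and
$$
M_j=\sup_{0\le t\le1}\int_{\Omega_j(t)}s,\qquad B_j=\int_0^1\!\!\int_{\Omega_j(t)}s\,\av{1+|u|^2}.
$$
These sequences are nonincreasing, $M_0+B_0\le C_\theta\eta$, and $s(0)=0$ in $\Omega_0(0)$. As $\lambda+\theta\le3\theta$ for $t\ge1/2$, it suffices to prove that $M_j\to0$.

Let $q=4^{n+1}$. We will show that, for a small $\gamma_\theta\in(0,1)$, the hypothesis
\begin{equation}\label{ind}
M_i\le\gamma_\theta\,q^{-i}\qquad\text{for }0\le i\le j
\end{equation}
implies
\begin{equation}\label{rec}
B_{j+3}\le Cc_*B_j,\qquad M_{j+3}\le C_\theta2^jB_j.
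\end{equation}
Granting this, fix $c_*$ so that $Cc_*\le(2q)^{-3}$. For small $\eta$, \eqref{ind} and the bound $B_j\le(2q)^{2-j}B_0$ hold for $j\le2$. By \eqref{rec} they then hold for every $j$, and the proposition follows.

\medskip\noindent\emph{Step 2: splitting the velocity.}
Let $\cF_j=(sw+\nu m)\one_{\Omega_j}$. By \eqref{mbound}, $|\cF_j|\le Cs(1+|u|)\one_{\Omega_j}$. Let $\Gamma$ be the fundamental solution of the Laplacian in $\Omega$. If $|X|$ denotes the distance to the origin, and $L=\infty$ when $\X=\R^d$, then
$$
|\nabla\Gamma|\le C(|X|^{-d}+L^{-d}),\qquad|\nabla^2\Gamma|\le C|X|^{-n}.
$$
Define the pressure and the velocity generated in $\Omega_j$ by
$$
p_j=-\Gamma*\di\cF_j,\qquad\mu_1u_j+\cF_j=-\nabla p_j.
$$
Then $\di u_j=0$ and $\|u_j\|_2\le C\|\cF_j\|_2$. The rest of the velocity is
$$
u-u_j=U+(v-u_0)+\sum_{i<j}(u_i-u_{i+1}).
$$
Put $Z^2=\int_{\{y>\theta\}}(s+|v|^2)\,dX$. The field $v-u_0$ has zero divergence and zero curl in $\Omega_0$, so it is harmonic there. Its $L^2(\Omega_0)$ norm is at most $CZ$, so it is bounded by $C_\theta Z$ in $\Omega_1$. For $i<j$, the source of $u_i-u_{i+1}$ lies at distance at least $\theta2^{-i-3}$ from $\Omega_{j+1}$. Hence in $\Omega_{j+1}$
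$$
|u_i-u_{i+1}|\le C_\theta2^{in}\|\cF_i\|_1\le C_\theta2^{in}M_i^{1/2}Z\le C_\theta2^{-i}Z.
$$
We can therefore fix $A_\theta$, independently of $j$ and $\lambda$, so that
\begin{equation}\label{alpha}
\alpha:=\ep+\|u-u_j\|_{L^\infty(\Omega_{j+1})}\qquad\text{satisfies}\qquad\av{\alpha^2}\le8\ep^2+A(t).
\end{equation}

Next we split $\nabla\Gamma$ at $|X|=1$. The inner part lies in $L^{2n/(2n-1)}$. The outer part is bounded by $C(1+|x|)^{-d}\in L^2(\X)$. The band $\Omega_{j+1}\setminus\Omega_{j+2}$ has vertical width less than one, so the inequalities of Young, Minkowski and H\"older give
\begin{equation}\label{pj}
\int_{\Omega_{j+1}\setminus\Omega_{j+2}}p_j^2\le C\big(\|\cF_j\|_{2n/(n+1)}+\|\cF_j\|_1\big)^2\le CM_j^{1/n}\int_{\Omega_j}s(1+|u|^2).
\end{equation}

\medskip\noindent\emph{Step 3: the energy above a level.}
Let $\varphi$ be a nondecreasing function of $y-\lambda(t)$ which vanishes outside $\Omega_{j+1}$, equals one in $\Omega_{j+2}$, and satisfies $|\nabla\varphi|\le C_\theta2^j$. Let $\Phi$ be the primitive of $\varphi^2$ which vanishes outside $\Omega_{j+1}$. Since $s(1+y)$ and $J$ are integrable in $\{y>\theta\}$, we may test \eqref{A1} with $\Phi$:
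$$
\frac d{dt}\int s\Phi=\int\varphi^2\big(\av J\cdot N-sg_t-s\lambda'\big),\qquad-\lambda'\le c_*-\Theta.
$$
In $\Omega_{j+1}$ the definitions of $u_j$ and $\beta$ give
\begin{align*}
su_j\cdot e&=-u_j\cdot\nabla p_j-\mu(s)|u_j|^2-\nu m\cdot u_j+O(\alpha s|u_j|),\\
m\cdot e&=-\beta-\nu m\cdot u_j+O(\alpha|m|).
\end{align*}
Also $J\cdot N-sg_t=(su_j+m)\cdot e+O(\alpha(s+s|u_j|+|m|))$, and $|m|^2\le Cs\beta$. By \eqref{coercive},
$$
J\cdot N-sg_t\le-c(|u_j|^2+\beta)-u_j\cdot\nabla p_j+C(\alpha+\alpha^2)s.
$$
By \eqref{alpha} we can choose $\ep_2$ and $C_1$, depending on $c_*$ but not on $\theta$, so that $C\av{\alpha+\alpha^2}\le c_*+\Theta/2$. The pressure term satisfies $|\int\varphi^2u_j\cdot\nabla p_j|\le2\|\varphi u_j\|_2\|p_j\nabla\varphi\|_2$. Write $\cD_j=\av{|u_j|^2+\beta}$. Using \eqref{pj} and $s\Phi=0$ at $t=0$, we obtain
\begin{equation}\label{level}
\sup_t\int s\Phi+\int_0^1\!\!\int\varphi^2(\cD_j+\Theta s)\le\big(Cc_*+C_\theta4^jM_j^{1/n}\big)B_j\le Cc_*B_j,
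\end{equation}
provided $\gamma_\theta$ is small. Since $\Phi\ge\theta2^{-j-3}$ in $\Omega_{j+3}$, this proves the second inequality in \eqref{rec}.

\medskip\noindent\emph{Step 4: the dissipation controls the mass.}
We apply Lemma \ref{good} with the backward intervals $I_\rho(t)=(t-\rho,t)$ and the radius $r_j=\theta2^{-j-6}$. Let $X\in\Omega_{j+3}(t)$. Because $\lambda'\ge-1$, the part of $Q_{r_j}(X,t)$ with $t'\ge0$ is contained in the sets $\Omega_{j+2}(t')$, where $\varphi=1$. If the cylinder reaches negative times, we extend all the fields there by zero. The continuity equation is preserved because $s(0)=0$ in $\Omega_{j+2}(0)$, and \eqref{A4} is preserved because $a\ge0$.

By \eqref{alpha}, in this cylinder
$$
\av{|u|^2+\beta}\le2\varphi^2\cD_j+16\ep^2+2A.
$$
We may assume $16\ep^2\le\eta_0/4$. Then almost every such point $(X,t)$ is $r_j$-good, unless $t\in\mathcal T$ or the maximal function of $\varphi^2\cD_j$ exceeds $\eta_0/4$ there. The latter happens on a set of measure at most $C\iint\varphi^2\cD_j$.

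None of these good points is heavy. Indeed $\fint_{Q^-_{r_j}}s\le CM_jr_j^{-n}<1/2$ if $\gamma_\theta$ is small, which is incompatible with Lemma \ref{good} i). So $s\le C\cD_j$ at these points, by \eqref{pure}. As $\one_{\mathcal T}\le\Theta$, we have shown that
$$
\int_0^1\!\!\int_{\Omega_{j+3}}s\le C\int_0^1\!\!\int\varphi^2(\cD_j+\Theta s).
$$
Finally $s\av{|u|^2}\le2\cD_j+(16\ep^2+2\Theta)s$ in $\Omega_{j+3}$, so $B_{j+3}$ obeys the same bound. With \eqref{level} this is the first inequality in \eqref{rec}.
\end{proof}

\section{Closing the argument}

We now prove Theorem \ref{main}. Assume first that
\begin{equation}\label{normal}
H\le c_*/2,\qquad E_0\le\eta_*,\qquad L\ge1,\qquad T>3,
\end{equation}
with $\eta_*$ small. Let $r_j=2^{-j}$. Starting from $t_0=0$ and $g^0=0$, we construct times $t_j$ and comparison flows $g^j$ on $[t_j,\infty)$, of size at most $\ep_2$, such that
\begin{equation}\label{state}
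\cE_j:=E[s(t_j)|g^j(t_j)]\le E_0\,r_j^{2l+3},\qquad s(t_j)=\chi_{g^j(t_j)}\ \text{ for }|z-g^j(t_j)|>c_*r_j/2.
\end{equation}
Let $\theta\le c_*/24$ be a constant to be fixed in a moment, and let $\eta_*\le\eta(\theta)$.

Suppose that \eqref{state} holds for $j$. Proposition \ref{stab} provides a time $t_{j+1}\in[t_j+r_j/2,t_j+r_j]$ and a function $h$ satisfying \eqref{stab2}. Write $g=g^j(t_{j+1})$ and $\rho=3\theta r_j$. Since $2l+3\ge n+1$, Proposition \ref{clear} applies and gives $s(t_{j+1})=\chi_g$ for $|z-g|>\rho$. Consequently, truncating $h$ at the heights $\pm\rho$ increases none of the terms in \eqref{stab2}, and we may assume $|h|\le\rho$.

Let $h_j$ be the convolution of $h$ with a nonnegative mollifier at scale $\rho$. Then
$$
|h_j|\le\rho,\qquad\|h-h_j\|_2^2\le C\rho\|h\|^2_{\dot H^{1/2}},\qquad\|h_j\|_{H^l}\le C\rho^{-l}\|h\|_2\le C_\theta E_0^{1/2}r_j.
$$
We have $s(t_{j+1})=\chi_{g+h_j}$ for $|z-g-h_j|>2\rho$, and $2\rho\le c_*r_{j+1}/2$. Moreover, by \eqref{stab2},
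$$
E[s(t_{j+1})|g+h_j]\le2\rho\,\|s(t_{j+1})-\chi_{g+h}\|_1+\tfrac12\|h-h_j\|_2^2\le C\theta\,\cE_j,
$$
with $C$ independent of $\theta$. We fix $\theta$ so that $C\theta\le2^{-2l-3}$, and define
$$
g^{j+1}(t)=S(t-t_{j+1})(g+h_j).
$$
Then \eqref{state} holds for $j+1$. By Proposition \ref{small} i),
\begin{equation}\label{cauchy}
\sup_{t\ge t_{j+1}}\|g^{j+1}(t)-g^j(t)\|_{H^l}\le CE_0^{1/2}r_j.
\end{equation}
Summing, all the flows satisfy $\|g^j(t)\|_{H^l}\le CE_0^{1/2}$, with $C$ independent of $j$. If $\eta_*$ is small, they are therefore well defined and have size at most $\ep_2$. This closes the induction.

The times $t_j$ increase to some $t_\infty\le2$. By \eqref{cauchy}, $g^j(t_\infty)$ converges in $H^l$ to a function $f_\infty$ with $\|f_\infty\|_{H^l}\le CE_0^{1/2}$. For $j\ge1$, Proposition \ref{stab} on $[t_j,t_\infty]$ gives
$$
E[s(t_\infty)|g^j(t_\infty)]\le C\cE_j\to0.
$$
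By Fatou's lemma, $s(t_\infty)=\chi_{f_\infty}$. Let $f(t)=S(t-t_\infty)f_\infty$. We apply \eqref{stab1} with this comparison flow on successive intervals, and find $\cE=D=0$ for $t_\infty\le t<T$. That is, $s=\chi_f$, $m=0$, and $u$ is the classical velocity.

For $t\ge3$ we have $t-t_\infty\ge t/3$. Thus Proposition \ref{small} iii) gives \eqref{decay} and analyticity. Part ii) gives $|\nabla f|\le1$ and $1+\nu f_t\ge1/2$ when $\eta_*$ is small.

In the general case take $R=C(H+E_0^{1/(d+2)})$ as the unit of length and time. The new height and energy are $H/R$ and $E_0/R^{d+2}$, and they satisfy \eqref{normal} for large $C$. If the solution is periodic with $L<R$, we first regard it as periodic with a period $L'\in[R,2R]$ which is a multiple of $L$. The energy of the larger cell is at most $(2R)^dH^2$, so the rescaled energy is at most $2^d(H/R)^2$, which is again small. Estimate \eqref{decay} is invariant under both operations. Theorem \ref{main} follows with $T_*=3R$. \qed

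\begin{rem}
The linear growth of $T_*$ under dilations of the datum is optimal. If $s_0$ is not nonincreasing in $z$, then by weak continuity the same is true of $s(t)$ during a positive time. Dilating the solution by $R$ multiplies both that time and $T_*$ by $R$.
\end{rem}

\section{Appendix}

Here we prove Theorem \ref{exist}. In this section the constants depend only on $d,\mu_1,\mu_2$.

\subsection{The approximation}

Let $O_k$ be the ball $\{|X|<k\}$ if $\X=\R^d$, and $\X\times(-k,k)$ in the periodic case. Put $\kappa_k=1/(k|O_k|)$. In $O_k\times(0,k)$ we solve
$$
\partial_ts_k+\di J_k=\kappa_k\Delta s_k,\qquad\di u_k=0,\qquad s_k(0)=s_0,
$$
with $u_k$ and $J_k$ given by \eqref{darcy}, and with $u_k$ and $J_k-\kappa_k\nabla s_k$ tangent to the boundary.

To obtain a solution, take $\tilde s\in L^2$ and truncate it to $[0,1]$. Solve the uniformly elliptic Neumann problem for the pressure, and then the linear heat equation with the resulting flux $\tilde J$. This flux is bounded in $L^2$ independently of $\tilde s$, and depends continuously on it. By the Aubin-Lions lemma and Schauder's theorem there is a fixed point $s_k\in L^2H^1\cap C_tL^2$. Testing with $\min(s_k,0)$ and $(s_k-1)_+$ shows that $0\le s_k\le1$.

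We have $m_k=-G(s_k)w_k$, so $\beta_k=G(s_k)|w_k|^2$, and
$$
J_k\cdot e=-\big(\mu(s_k)|u_k|^2+2\nu m_k\cdot u_k+\beta_k\big)-u_k\cdot\nabla p_k.
$$
Note that $|\partial O_k|\le C|O_k|/k$. Testing the equation with $z$ and with $s_k$, and using \eqref{coercive}, we obtain for $t\le k$
\begin{equation}\label{apriori}
\int_{O_k}|s_k(t)-\chi_0||z|+c\int_0^t\!\!\int_{O_k}(|u_k|^2+\beta_k)\le E_0+\frac Ck,\qquad
\kappa_k\int_0^k\!\!\int_{O_k}|\nabla s_k|^2\le C|O_k|.
\end{equation}
In particular $\kappa_k\nabla s_k\to0$ in $L^2$. By the chain rule, \eqref{entropy} holds up to the divergence of a field which tends to zero in $L^2$. The same is then true of \eqref{three}, with $a_k\ge0$ and
\begin{equation}\label{ab}
a_k+|b_k|+|m_k|\le C\omega_k(1+|u_k|),\qquad\omega_k=\omega(s_k).
\end{equation}

Along a subsequence, $s_k(t)\to s(t)$ weak-$*$ for every $t$. The limit is weak-$*$ continuous, $s(0)=s_0$, and $E[s(t)|0]\le E_0$. Expanding the square we see that, for every $t$,
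\begin{equation}\label{var}
\omega_k+(s_k-s)^2\to\omega(s)\qquad\text{weak-}*.
\end{equation}

We extend $Y_k=(u_k,J_k)$ by zero. It is a bounded sequence in $L^2((0,\infty);\mathcal Y)$, where $\mathcal Y=L^2(\Omega;\R^{2n})$. By the biting lemma, for a subsequence there are sets of times $\mathcal A_k$ with $\sum|\mathcal A_k|<\infty$ such that $\|Y_k\|^2\one_{\mathcal A_k^c}$ is uniformly integrable on bounded intervals. We describe the oscillations in time by a Young measure.

\begin{lemma}\label{young}
For a further subsequence there is a measurable $Y(t,\varpi)\in\mathcal Y$ which, for almost every $(t,\varpi)$, is the weak limit of a subsequence of $Y_k(t)$, and which has the following property. Let $\Psi_k$ be uniformly integrable on a bounded interval, and let $\Psi$ be a Borel function. Suppose that, for almost every $t$, $\limsup\Psi_{k'}(t)\le\Psi(t,Y')$ along every subsequence with $Y_{k'}(t)\wto Y'$. Then
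$$
\limsup_k\int\Psi_k\,dt\le\int\av{\Psi(t,Y(t,\cdot))}\,dt.
$$
\end{lemma}

\begin{proof}
We use two facts from \cite{Balder}. A tight sequence of measurable maps into a Polish space has a subsequence which generates a Young measure. For almost every $t$, that measure is carried by the limit points of the values at $t$.

Embed $\mathcal Y$ compactly in a separable Hilbert space $\mathcal Y'$. Apply these facts to $(Y_k,\|Y_k\|_{\mathcal Y})\in\mathcal Y'\times\R$, and represent the first marginal as the law of $Y(t,\cdot)$ on $(0,1)$. Given $\Psi_k$, take a subsequence which realizes the upper limit, and apply them again to $(Y_k,\|Y_k\|_{\mathcal Y},\Psi_k)$. The first marginal is unchanged. At each limit point, the last coordinate is at most $\Psi(t,\cdot)$ evaluated at the first. By uniform integrability, $\int\Psi_k$ converges to the integral of the last coordinate.
\end{proof}

We write $Y=(u,J)$ and define $m=J-su$. Applied to linear functionals, the lemma gives $Y_k\wto\av Y$ in space-time. This proves the continuity equation in \eqref{A1}.

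\subsection{Limits at a fixed time}

Fix $t$ outside a null set, and a subsequence along which $Y_k(t)$ converges weakly. We again call the limit $(u,J)$, and put $m=J-su$ and $v_k=u_k-u$. The last two equations of \eqref{A1} are linear in $(s,u,J)$, so they pass to the limit. The div-curl lemma gives $v_k\cdot\nabla p_k\to0$ in distributions, that is,
$$
\mu(s_k)|v_k|^2+s_kv_k\cdot w+\nu m_k\cdot v_k\to0.
$$
Now $\beta_k=-m_k\cdot w-\nu m_k\cdot v_k$ and $s_kv_k+m_k=J_k-s_ku\wto m$. Hence
\begin{equation}\label{divcurl}
\mu(s_k)|v_k|^2+2\nu m_k\cdot v_k+\beta_k\to-m\cdot w=\beta\qquad\text{in distributions.}
\end{equation}
The left side equals
$$
\mu_1\frac{|(1-s_k)v_k-m_k|^2}{1-s_k}+\mu_2\frac{|s_kv_k+m_k|^2}{s_k}.
$$
By convexity and lower semicontinuity, $\beta\ge|m|^2\big(\frac{\mu_1}{1-s}+\frac{\mu_2}s\big)=|m|^2/G$. This is \eqref{A2}.

Let $\phi$ be a test function. By \eqref{divcurl} and \eqref{coercive},
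\begin{equation}\label{two}
\limsup\int\phi^2(|v_k|^2+\beta_k)\le C\int\phi^2\beta,\qquad
\int\phi^2(|u|^2+\beta)\le C\liminf\int\phi^2(|u_k|^2+\beta_k).
\end{equation}
We have $J_k-J=(s_k-s)u+s_kv_k+m_k-m$ and $\omega_k\le C(\beta_k+\omega_k|u_k|^2)$. With \eqref{var} and \eqref{two}, these give
\begin{equation}\label{quad}
\limsup\int\phi^2\big(|v_k|^2+|J_k-J|^2+\omega_k(1+|u_k|^2)\big)\le C\int\phi^2(\beta+G|u|^2).
\end{equation}
Finally, by the Cauchy-Schwarz inequality and Lebesgue's differentiation theorem, any weak limit of $\omega_k|v_k|$ is at most $C(G\beta)^{1/2}\le CG|w|$. Thus
\begin{equation}\label{lin}
\limsup\int\phi^2\omega_k(1+|u_k|)\le C\int\phi^2G(1+|u|).
\end{equation}

\subsection{The remaining conditions}

By \eqref{ab}, \eqref{lin} and Lemma \ref{young}, the space-time weak limits of $a_k$, $b_k$ and $m_k$ are bounded by $CG\av{1+|u|}$. By \eqref{mbound}, so is $\av m$. Passing to the limit in the last inequality of \eqref{three} we obtain \eqref{A4}.

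To prove \eqref{A3}, let $Y^\rho$ denote the mollification of $Y$ in space at scale $\rho$. We apply Lemma \ref{compact} to the relations \eqref{three} for $s_k$, in which $Y_k$ is differentiated only in space. We distribute the terms as follows:
\begin{itemize}
\item the derivatives of $Y_k^\rho$ are bounded in $L^1_{loc}$, and go into $\lambda^i_k$;
\item for $t\notin\mathcal A_k$, the terms $Y_k-Y_k^\rho$, $a_k$, $b_k$ and $m_k$ go into $F^i_k$;
\item the same terms for $t\in\mathcal A_k$, and the diffusive fluxes, tend to zero in $L^{3/2}_{loc}$, and go into $R^i_k$.
\end{itemize}
The functions $t\mapsto\int\phi^2|F^i_k|^2dX$ are uniformly integrable. At a fixed time, weak convergence of $Y_k$ implies convergence of $Y_k^\rho$ in $L^2_{loc}$. So \eqref{var}, \eqref{quad} and Lemmas \ref{compact} and \ref{young} give
$$
\iint\phi^2\omega(s)=\lim_k\iint\phi^2\big(\omega_k+(s_k-s)^2\big)\le C\iint\phi^2\av{\beta+G|u|^2+|Y-Y^\rho|^2}.
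$$
By \eqref{apriori}, the second inequality in \eqref{two}, and Lemma \ref{young} applied to $-\one_{\mathcal A_k^c}\int\phi^2(|u_k|^2+\beta_k)\,dX$, we have
$$
\int_0^\infty\!\!\int_\Omega\av{|u|^2+\beta}\le CE_0.
$$
In particular $Y\in L^2$, and letting $\rho\to0$ above gives \eqref{A3}. Then $G\le C\av{|u|^2+\beta}$ is integrable, so the solution has finite energy. This proves Theorem \ref{exist}. \qed

\begin{rem}
A stable classical finite-energy solution on $[0,T)$, $T<\infty$, can be continued in this way past any singularity. By \eqref{stab1} with $g=0$, it has a weak-$*$ limit $s(T)$ of finite energy, which we take as a new datum. The two pieces together satisfy \eqref{A4}, because $a=0$ before $T$ and $a\ge0$ afterwards. If the original datum is as in Theorem \ref{main}, the continuation is classical again from the time $T_*$ on.
\end{rem}

\end{document}
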